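\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{exap}{Example}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\bY}{\mathbf Y}
\newcommand{\YY}{\mathbb Y}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ds}{D^{\mathrm s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\newenvironment{pf}{\par\noindent{\bf Proof}: }{\hfill$\diamond$\par\medskip}

\title{Lipschitz Functions of Semimartingales\\ and Their Rough Path Integrals}
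\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two main results about an arbitrary continuous semimartingale $X$ in
$\R^d$, with no ellipticity, Markov or time reversal assumption. The first is that
the Stratonovich line integral $\int\omega(X)\circ dX$ extends continuously to all
measurable one-forms such that $\omega$ and $d\omega$ are locally bounded. The second
is that $F(X)$ is, in a canonical way, a geometric rough path for every Lipschitz map
$F$. The lift is the limit of the polygonal approximations along any stopping time
partitions with vanishing mesh. It is continuous in $F$ and satisfies a
Burkholder--Davis--Gundy inequality. In particular $\int g(X)\circ df(X)$ exists as a
limit of Riemann sums for all Lipschitz $f$ and $g$, and the remainders in generalized
It\^o formulae for Lipschitz functions can jointly drive differential equations.
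The approximation theorem fails for every weaker modulus of continuity. The proofs
rest on a deterministic theorem, obtained from a Monge--Amp\`ere equation: a bounded
vector field with bounded curl becomes one-sided Lipschitz after the addition of a
gradient.
\end{abstract}

\section{Introduction}

For a smooth function $f$ of a continuous semimartingale $X$, It\^o's formula does two
things. It splits $f(X)$ into a stochastic integral and a correction, and it shows that
one can again integrate against $f(X)$. When $f$ is not smooth one still writes
\begin{equation}\label{ito}
f(X_t)=f(X_0)+\int_0^t H_s\cdot dX_s+A_t ,
\end{equation}
with $H$ a version of $\nabla f(X)$, and much work has gone into describing $A$. In one
dimension $A$ is an integral of the local time against $f''$ if $f$ is convex (Meyer
\cite{Me}), and an integral of $f'$ against the local time if $f$ is Lipschitz (Bouleau
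and Yor \cite{BY}). Time dependent functions were treated, among others, by Elworthy,
Truman and Zhao \cite{ETZ} and Lowther \cite{Lo}. Feng and Zhao \cite{FZ1}, whose paper is
our starting point, used Young integration to give $A$ a pathwise meaning beyond the
bounded variation case. They left aside the multiplicative, or iterated, integrals of
Lyons \cite{Ly}, and later took them up in the space variable \cite{FZ3}. In higher
dimensions there is no local time. The formulae of F\"ollmer and Protter \cite{FP} and
Moret and Nualart \cite{MN} use nondegeneracy of $X$, and that of Feng and Zhao \cite{FZ2}
uses mixed derivatives of $f$. See Ananova and Cont \cite{AC} for a recent pathwise approach.

This paper concerns the second half of It\^o's formula. A Lipschitz function of a
semimartingale need not be a semimartingale. Can one nevertheless integrate such
processes against each other, and solve differential equations driven by them? They
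have finite $p$-variation for $p>2$ and in general no better, so Young's theory does not
apply. What is needed is their L\'evy area.

We show that it always exists. For every continuous semimartingale $X$ in $\R^d$ and all
Lipschitz $f,g$, the limit
\begin{equation}\label{sums}
\int_0^t g(X)\circ df(X)=\lim\sum_i\frac{g(X_{\tau_i\wedge t})+g(X_{\tau_{i+1}\wedge t})}2
\bigl(f(X_{\tau_{i+1}\wedge t})-f(X_{\tau_i\wedge t})\bigr)
\end{equation}
exists in probability along any stopping time partitions with vanishing mesh (Theorem
\ref{WZ}). For a Lipschitz map $F:\R^d\to\R^m$ these integrals turn $Y=F(X)$ into a
geometric $p$-rough path $\bY$, $2<p<3$. If $X=X_0+M+V$ is the canonical decomposition, then
\begin{equation}\label{BDG}
\E\|\bY\|_{p\text{-var}}^q\le C\Lip(F)^q\,
\E\bigl(\tr\langle M\rangle_T+|V|_T^2\bigr)^{q/2},\qquad 0<q<\infty ,
\end{equation}
where $|V|$ is the total variation. Moreover $\bY$ is continuous under locally uniform
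convergence of $F$ with bounded Lipschitz constants (Theorem \ref{lift}). For Lipschitz $f$,
the remainder $A$ in (\ref{ito}) is a Lipschitz function of the semimartingale
$(X,\int H\cdot dX)$, and time may be taken as a coordinate. Hence any finite family of
such remainders, together with the underlying semimartingales, is a rough path.

These statements come from a result on line integrals. The classical Stratonovich integral
of a one-form $\omega$ involves the symmetric part $\Ds\omega$ of its derivative. We prove
that it is controlled by $\omega$ and the antisymmetric part alone. It therefore extends
to all flat one-forms in the sense of Whitney \cite{Wh}, for instance to $g\,df$ (Theorem
\ref{flat}). Such a form is only defined almost everywhere, while $X$ may stay in a
Lebesgue null set.

Let us compare this with what was known. Semimartingales are rough paths (Coutin and
Lejay \cite{CL}, Friz and Victoir \cite[Chapter 14]{FV}). This covers maps $F$ whose components
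are differences of convex functions and, by rough integration \cite{FH}, maps of class
$C^{1+\eps}$. Any continuous path of finite $p$-variation, $2<p<3$, has some lift \cite{LV},
but not a canonical one. For symmetric Markov processes, integrals of nonsmooth forms and
areas were constructed by Nakao \cite{Na} and Lyons and Stoica \cite{LS}; see also
\cite[Chapter 16]{FV}, and Sauzedde \cite{Sa} for Green's formula along planar Brownian
motion. Those constructions use reversibility or the explicit law of the process. To our
knowledge, (\ref{sums}) was not known for general semimartingales even when $f$ and $g$ are $C^1$.

The idea of the proof is as follows. Exact forms are trivial to integrate, so we may
replace $\omega$ by $v=\omega+\nabla\varphi$. If $v$ could be made Lipschitz we would be
done, but this is impossible in general (Preiss \cite{Pr}, McMullen \cite{Mc}). However
$d\langle M\rangle$ is positive semidefinite, so half of the Lipschitz condition is enough.
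We prove in Theorem \ref{gauge} that $\varphi$ can be chosen with
\begin{equation}\label{onesided}
\Ds\omega+D^2\varphi\ge -C_d\|\curl\omega\|_\infty\,\Id ,
\end{equation}
together with a refinement that gives continuity in $\omega$. For (\ref{onesided}) we borrow
a method from complex geometry. It combines Lamari's duality lemma \cite{La} with a
Monge--Amp\`ere equation whose right side is built from the dual variable. The method is
due to Chiose \cite{Ch}, Xiao \cite{Xi} and Popovici \cite{Po}, and our Lemma \ref{pop} is
modelled on the estimate in \cite{Po}. Serre \cite{Se} makes a related use of periodic
Monge--Amp\`ere equations for positive matrix fields. What makes the method apply here is
that the curl changes the total Monge--Amp\`ere mass only at second order (Lemma \ref{mass}).

Apart from standard stochastic calculus and rough path theory, we use a solvability theorem
of Tosatti and Weinkove \cite{TW} and, in Section 6 only, differentiability theorems of
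Alberti, Bate and Marchese \cite{AM,ABM}. They are stated where they are needed. We do not
treat jumps. The constants depend on the dimension, and the exceptional null sets may
depend on $F$ or $\omega$.

\section{Periodic vector fields with bounded curl}

We take $d\ge2$, adding a coordinate if necessary, and identify one-forms with vector
fields. Write
\[
D\omega=(\partial_j\omega_i)_{ij},\qquad \Ds\omega=\tfrac12(D\omega+D\omega^{\top}),\qquad
\curl\omega=D\omega-D\omega^{\top}.
\]
The symmetric and the positive semidefinite $d\times d$ matrices are denoted by $\Sym$ and
$\Sym_+$, with $A:B=\tr(A^{\top}B)$ and $|A|^2=A:A$. For $J\subset\{1,\dots,d\}$, $A_J$ is
the principal submatrix, and $\det A_\emptyset=1$. The supremum norm is $\|\cdot\|$. We fix
a smooth even probability density $\rho$ supported in the unit ball, and put
$\rho_\delta=\delta^{-d}\rho(\cdot/\delta)$. In Sections 2 and 3, $C$ denotes constants
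depending only on $d$.

In this section all functions live on $\T^d=\R^d/\Z^d$. We need the following fact. If
$G$ is a smooth field of positive definite matrices and $h>0$ is smooth, then there are a
smooth $\varphi$ and a constant $\kappa>0$ with
\begin{equation}\label{MA}
G+D^2\varphi>0,\qquad \det(G+D^2\varphi)=\kappa h .
\end{equation}
Indeed, by \cite[Corollary 1]{TW}, for a compact Hermitian manifold with fundamental form
$\Omega$ and complex dimension $d\ge2$, and a smooth function $U$, there are a unique number
$b$ and a unique smooth $u$ such that $\Omega+i\partial\bar\partial u>0$, $\sup u=0$ and
$(\Omega+i\partial\bar\partial u)^d=e^{U+b}\Omega^d$. Apply this on
$\mathbb C^d/(\Z^d+i\Z^d)$ with metric $G(\mathrm{Re}\,z)$ and $U=\log(h/\det G)$. By
uniqueness $u$ depends only on $\mathrm{Re}\,z$, and $\varphi=u/4$ solves (\ref{MA}).

\begin{lem}\label{mass}
There is $C_1=C_1(d)\ge1$ with the following property. If $v$ is a smooth vector field with
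$S=\Id+\Ds v>0$ and $\|\curl v\|\le\theta\le1$, then
\[
\int\det S_J\le1\quad\text{for all }J,\qquad\text{and}\qquad \int\det S\ge1-C_1\theta^2 .
\]
\end{lem}
\begin{pf}
Write $\Id+Dv=S+A$ with $A=\frac12\curl v$. When the other variables are fixed,
$x_J\mapsto x_J+v_J(x)$ is a map of degree one of a torus. Hence $\int\det(S+A)_J=1$. The
matrix $S_J^{-1/2}A_JS_J^{-1/2}$ is antisymmetric, so its nonzero eigenvalues come in
conjugate imaginary pairs. Therefore $\det(S+A)_J\ge\det S_J$, which gives the first claim.

Now expand $\det(S+A)$ in products of a minor of $A$ and the complementary minor of $S$. The
terms linear in $A$ add up to $\mathrm{cof}(S):A=0$. The minors of $S$ of a given order form
a positive definite matrix, so each is bounded in absolute value by a principal one. Thus
$\det(S+A)\le\det S+C\theta^2\sum_J\det S_J$. Integrate and use the first claim.
\end{pf}

Let $\mathcal M$ be the set of smooth fields $\mu$ of positive definite matrices such that
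$\int D^2\varphi:\mu=0$ for all smooth $\varphi$. The next lemma is a real version of
Lamari's lemma \cite{La}.

\begin{lem}\label{dual}
Let $g:\T^d\to\Sym$ be continuous, and let $\ell:\Sym_+\to\R$ be continuous, concave and
positively homogeneous of degree one. Suppose $\int g:\mu\ge\int\ell(\mu)$ for all
$\mu\in\mathcal M$. Then for each $\eta>0$ there is a smooth $\varphi$ with
\[
(g+D^2\varphi)(x):b\ge\ell(b)-\eta\tr b\qquad(x\in\T^d,\ b\in\Sym_+).
\]
\end{lem}
\begin{pf}
Let $\mathcal U$ be the set of $P\in C(\T^d,\Sym)$ with $P(x):b>\ell(b)$ for all $x$ and all
$b\in\Sym_+\setminus\{0\}$. It is open, convex and nonempty. It is stable under mollification
and under addition of continuous $\Sym_+$-valued fields. If the conclusion fails, no field
$g+\eta\Id+D^2\varphi$ belongs to $\mathcal U$. The Hahn--Banach theorem then gives a nonzero
$\Sym$-valued measure $\nu$ which annihilates all Hessians and satisfies
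\[
\int(g+\eta\Id):d\nu\le\int P:d\nu\qquad(P\in\mathcal U).
\]
Necessarily $\nu$ is $\Sym_+$-valued, so $\mu_\delta=\nu*\rho_\delta+\delta\Id\in\mathcal M$.
Apply the last inequality to $P*\rho_\delta$ and use $\tr P>\ell(\Id)$. This gives
\[
\int(g+\eta\Id):d\nu\le\int P:\mu_\delta-\delta\ell(\Id)\qquad(P\in\mathcal U).
\]
At each positive definite matrix, $\ell$ is touched from above by a linear function.
Patching these by a partition of unity and adding a small multiple of $\Id$, we get
$\inf_{P\in\mathcal U}\int P:\mu_\delta=\int\ell(\mu_\delta)\le\int g:\mu_\delta$. Letting
$\delta\to0$ yields $\eta\tr\nu(\T^d)\le0$, a contradiction.
\end{pf}

Put $\theta_0=(2C_1)^{-1/2}$. For $|J|=k\ge1$ and $b\in\Sym_+$ let
$\gamma_J(b)=(\det b_J)^{1/k}$. This function is concave, and $k\gamma_J(b)\le\tr b$. We call
a smooth vector field $\omega$ \emph{admissible} if $\Id+\Ds\omega+D^2\varphi>0$ for some
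smooth $\varphi$.

\begin{lem}\label{pop}
If $\omega$ is admissible, $\|\curl\omega\|\le\theta\le\theta_0$ and $|J|=k\ge1$, then
\[
\int(\Id+\Ds\omega):\mu\ \ge\ k(1-C_1\theta^2)\int\gamma_J(\mu)\qquad(\mu\in\mathcal M).
\]
\end{lem}
\begin{pf}
Put $h=\gamma_J(\mu)$ and normalize $\mu$ so that $\int h=1$. By admissibility and (\ref{MA})
there is $v=\omega+\nabla\varphi$ with $S=\Id+\Ds v>0$ and $\det S=\kappa h$. Lemma
\ref{mass} gives $\kappa=\int\det S\ge1-C_1\theta^2$. Let $S'$ be the Schur complement of
$S_{J^c}$ in $S$. Then $S\ge S'\oplus0$ and $\det S'=\det S/\det S_{J^c}$. The inequality of
arithmetic and geometric means gives
\[
S:\mu\ \ge\ S':\mu_J\ \ge\ k(\det S')^{1/k}h\ =\ k\kappa^{1/k}
\Bigl(\frac{\det S_{J^c}}h\Bigr)^{-1/k}h .
\]
By Jensen's inequality for the probability measure $h\,dx$, and Lemma \ref{mass} again,
\[
\int(\Id+\Ds\omega):\mu=\int S:\mu\ \ge\ k\kappa^{1/k}\Bigl(\int\det S_{J^c}\Bigr)^{-1/k}
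\ \ge\ k(1-C_1\theta^2).
\]
\end{pf}

\begin{thm}\label{periodic}
Let $\omega$ be a smooth vector field on $\T^d$ with $\|\curl\omega\|\le1$. Let
$0<\theta\le\theta_0$ and $|J|=k\ge1$. Then there is a smooth $\varphi$ on $\T^d$ such that,
at every point,
\begin{equation}\label{per}
(\Ds\omega+D^2\varphi):b\ \ge\ -\frac{\tr b-k\gamma_J(b)}\theta-C\theta\tr b
\qquad(b\in\Sym_+).
\end{equation}
\end{thm}
\begin{pf}
We first show that $\theta\omega$ is admissible. Suppose that $t\omega$ is admissible for some
$t\in[0,\theta]$. Averaging Lemma \ref{pop} over the $d$ singletons gives
$\int(\Id+t\Ds\omega):\mu\ge\frac1{2d}\int\tr\mu$ on $\mathcal M$. By Lemma \ref{dual} there is
$\varphi$ with $\Id+t\Ds\omega+D^2\varphi\ge\frac1{4d}\Id$. So $t'\omega$ is admissible
whenever $|t'-t|\,\|\Ds\omega\|<\frac1{4d}$. Starting from $t=0$ we reach $t=\theta$ in
finitely many steps.

Lemma \ref{pop} now applies to $\theta\omega$. It gives $\int\Ds\omega:\mu\ge\int\ell(\mu)$ on
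$\mathcal M$, where $\ell(b)=\theta^{-1}(k\gamma_J(b)-\tr b)-C_1\theta\tr b$. Conclude by Lemma
\ref{dual} with $\eta=\theta$.
\end{pf}

\section{One-sided bounds on the whole space}

We now pass to $\R^d$. We need $\varphi$ to be small when $\omega$ is small. We also need
the lower bound to be almost zero when tested on matrices near a prescribed covariance $a$.

\begin{defi}
For $a\in\Sym_+$, $\eps\in\R$ and $K\ge0$, let
\[
\K(a,\eps,K)=\{S\in\Sym:\ S:b\ge-\eps-K|b-a|\ \text{ for all }b\in\Sym_+\}.
\]
\end{defi}
This set is convex, and with $S$ it contains every $S'\ge S$. Taking $b$ large of rank one
shows that its elements satisfy $S\ge-K\Id$. Also
\begin{equation}\label{add}
S\in\K(a,\eps,K),\quad R:a\ge-\eps',\quad |R|\le K'\quad\Longrightarrow\quad
S+R\in\K(a,\eps+\eps',K+K').
\end{equation}
In particular, for $c\ge0$, $S\ge-c\Id$ implies $S\in\K(a,c\tr a,c\sqrt d)$.

If $v=\omega+\nabla\varphi$ satisfies $\Ds v\ge-K\Id$ and $|e|=1$, then
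$t\mapsto e\cdot v(x+te)+Kt$ is nondecreasing. Averaging over $[0,s]$ gives
\begin{equation}\label{grad}
e\cdot v(x)\le\|\omega\|+\frac{\varphi(x+se)-\varphi(x)}s+\frac{Ks}2 .
\end{equation}
If $\varphi$ is periodic and $\|\omega\|\le1$, we take $s=1$, $e=\pm e_i$ and obtain
$\|\nabla\varphi\|\le C(1+K)$.

Let $\mathcal B_\delta$ be the set of smooth vector fields on $\R^d$ with
$\|\omega\|\le\delta$ and $\|\curl\omega\|\le1$.

\begin{lem}\label{glue}
Let $0<\delta\le1$, $\lambda>0$ and $\eps\ge0$. Suppose that for every $\Z^d$-periodic
$\omega\in\mathcal B_\delta$ there is a smooth $\varphi$ on $\R^d$ with $\|\varphi\|\le\lambda$
and $\Ds\omega+D^2\varphi\in\K(a,\eps,K)$ everywhere. Then for every
$\omega\in\mathcal B_\delta$ there is a smooth $\varphi$ with $\|\varphi\|\le C\lambda$ and
\[
\Ds\omega+D^2\varphi\in\K\bigl(a,\,C(\eps+\lambda\tr a),\,C(K+\lambda)\bigr)\quad\text{everywhere.}
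\]
\end{lem}
\begin{pf}
Let $Q_j=j/4+(-1/4,1/4)^d$, $j\in\Z^d$. Multiply $\omega$ by a cutoff equal to one on $Q_j$ and
supported in the concentric open unit cube, and extend periodically. After division by a
constant $c=c(d)$ the result lies in $\mathcal B_\delta$. So there is $\varphi_j$ with
$\|\varphi_j\|\le c\lambda$ and $\Ds\omega+D^2\varphi_j\in\K(a,c\eps,cK)$ on $Q_j$.

Choose nonnegative $\chi_j\in C_c^\infty(Q_j)$, translates of one another, with
$\sum\chi_j^2=1$. Set
\[
\varphi=c\lambda\log\sum_j\chi_j^2e^{\varphi_j/(c\lambda)},\qquad
p_j=\chi_j^2e^{(\varphi_j-\varphi)/(c\lambda)} .
\]
Then $\|\varphi\|\le c\lambda$, $\sum p_j=1$ and $p_j\le e^2\chi_j^2$. At a zero of $\chi_j$ the
function $\chi_j^2$ vanishes with its first two derivatives, so that term may be dropped when
we compute $D^2\varphi$ there. Convexity of $(t_j)\mapsto\log\sum e^{t_j}$ now gives
\[
D^2\varphi\ \ge\sum_{j:\,\chi_j\ne0}p_j\bigl(D^2\varphi_j+c\lambda D^2\log\chi_j^2\bigr)
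\ \ge\ \sum_jp_jD^2\varphi_j-C\lambda\,\Id ,
\]
because $\chi_j^2|D^2\log\chi_j^2|\le C$. The claim follows from the convexity of $\K$ and
(\ref{add}).
\end{pf}

Let $\Sigma=\{a\in\Sym_+:\tr a\le1\}$.

\begin{thm}\label{gauge}
(i) There is $C_0=C_0(d)$ such that, for all $\delta>0$ and $\omega\in\mathcal B_\delta$, some
smooth $\varphi$ and $v=\omega+\nabla\varphi$ satisfy
\[
\|\varphi\|\le C_0\delta^2,\qquad\|v\|\le C_0\delta,\qquad\Ds v\ge-C_0\Id .
\]
(ii) For each $\eps>0$ there are $K$ and a finite Borel partition $\Sigma_1,\dots,\Sigma_N$ of
$\Sigma$, depending only on $\eps$ and $d$, with the following property. For all $\delta>0$,
$\omega\in\mathcal B_\delta$ and $j\le N$, some smooth $\varphi_j$ and
$v_j=\omega+\nabla\varphi_j$ satisfy
\[
\|\varphi_j\|\le K\delta^2,\qquad\|v_j\|\le K\delta,\qquad
\Ds v_j(x):b\ge-\eps-K|b-a|
\]
for all $x\in\R^d$, $a\in\Sigma_j$ and $b\in\Sym_+$.
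\end{thm}
\begin{pf}
The bounds on $v$ and $v_j$ follow from the others by (\ref{grad}) with $s=\delta$. The
substitution $\omega\mapsto r\omega(\cdot/r)$, $\varphi\mapsto r^2\varphi(\cdot/r)$ shows that
each statement need only be proved for one value of $\delta$.

\smallskip
{\bf Step 1}: Part (i). Take $\delta=1$. For periodic $\omega$, Theorem \ref{periodic} with
$\theta=\theta_0$ gives a periodic $\varphi$ with $\Ds\omega+D^2\varphi\ge-C\Id$. By
(\ref{grad}), $\|\varphi-\varphi(0)\|\le C$. Now apply Lemma \ref{glue} with $a=0$ and $\eps=0$.

\smallskip
{\bf Step 2}: Let $\Pi$ be the projection on the first $k\ge1$ coordinates, and let
$0<\eps\le1/2$. We show that there are $\delta\in(0,1]$ and $K$, depending only on $\eps$ and
$d$, such that every $\omega\in\mathcal B_\delta$ has a smooth $\varphi$ with
\begin{equation}\label{step2}
\|\varphi\|\le C\eps,\qquad\Ds\omega+D^2\varphi\in\K(\Pi,C\eps,K).
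\end{equation}
By Lemma \ref{glue} we may assume $\omega$ periodic. In this step $K$ denotes various constants
depending only on $\eps$ and $d$. Put $\alpha=\eps^{d+1}$, so that $2\alpha\le\eps/2$.

Take $J=\{1,\dots,k\}$ and $\theta$ so small that the right side of (\ref{per}) is at least
$-\alpha/2$ at $b=\Pi$. That right side is continuous in $b$ and at least $-K|b|$. Hence it is
at least $-\alpha-K|b-\Pi|$ for a larger $K$. We obtain a periodic $\varphi_0$ with
\[
\Ds\omega+D^2\varphi_0\in\K(\Pi,\alpha,K),\qquad\|\nabla\varphi_0\|\le K .
\]
It remains to make this function small.

Write $x=(y,z)\in\T^k\times\T^{d-k}$, and let a bar denote the mean in $y$. Let $\Gamma\ge0$ be
the Green function of $\T^k$ plus a constant. With convolution in $y$ we have
$-\Delta_y(\Gamma*u)=u-\bar u$, and $\Gamma\in L^{d/(d-1)}(\T^k)$. Choose $r=r(\eps,d)$ so that
$\varphi_1=\varphi_0*\rho_r$ satisfies $\|\varphi_1-\varphi_0\|\le\alpha$. The first two
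derivatives of $\varphi_1$ are bounded by $K$. Testing with $b=\Pi$ and mollifying, we get
\[
\Delta_y\varphi_1\ge-\alpha-C\delta/r\ge-2\alpha
\]
if $\delta$ is small enough. Thus $\psi=\varphi_1-\bar\varphi_1=\Gamma*(-\Delta_y\varphi_1)$ is
at most $C\alpha$. As $\bar\psi=0$, we have $\int|\psi(y,z)|\,dy\le C\alpha$, and so
\begin{equation}\label{dip}
\bigl|\{y:\psi(y,z)<-\eps/4\}\bigr|\le C\eps^d\qquad\text{for every }z .
\end{equation}
The function $\varphi_2=\varphi_0-\bar\varphi_1$ satisfies $\|\varphi_2-\psi\|\le\alpha$. Since
$\Pi:D^2\bar\varphi_1=0$, we still have $\Ds\omega+D^2\varphi_2\in\K(\Pi,\alpha,K)$.

So $\varphi_2$ is small, except that it may be very negative on a small set. There we replace it
by the function $u$ given by part (i). We take $\delta$ small enough that $\|u\|\le\alpha$, and
note that $\Ds\omega+D^2u\in\K(\Pi,dC_0,K)$. Let $\Theta$ be smooth, convex and nondecreasing, with
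$\Theta(t)=t$ for $t\ge-\eps$ and $\Theta(t)=-2\eps$ for $t\le-3\eps$. Put
$\varphi_3=u+\Theta(\varphi_2-u)$. Then
\[
\|\varphi_3\|\le C\eps,\qquad D^2\varphi_3\ge\Theta'D^2\varphi_2+(1-\Theta')D^2u ,
\]
where $\Theta'=\Theta'(\varphi_2-u)\in[0,1]$ equals one on $\{\psi\ge-\eps/2\}$. Let
$\xi:\R\to[0,1]$ be smooth, equal to one on $(-\infty,-\eps/2]$ and zero on $[-\eps/4,\infty)$.
With $\beta=dC_0\,\xi(\psi)$ we have, at each point $x$,
\[
\Ds\omega+D^2\varphi_3\in\K(\Pi,\alpha+\beta(x),K).
\]
Finally put $w=-\Gamma*\beta$. By (\ref{dip}) and H\"older's inequality,
$\|w\|\le C\eps$ and $\bar\beta\le C\eps^d$. Moreover $\Pi:D^2w=\beta-\bar\beta$ and
$\|D^2w\|\le C\|D^2\beta\|\le K$. By (\ref{add}), $\varphi=\varphi_3+w$ satisfies (\ref{step2}).

\smallskip
{\bf Step 3}: Part (ii). A nonzero $a\in\Sigma$ can be written as $L\Pi L^{\top}$, with $L$
invertible and $\Pi$ as above. For a constant $c=c(L)$ and all $\omega\in\mathcal B_\delta$, the
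field $\tilde\omega(x)=c^{-1}L^{\top}\omega(Lx)$ lies in $\mathcal B_\delta$. Let $\tilde\varphi$ be
given for it by Step 2, and put $\varphi=c\,\tilde\varphi\circ L^{-1}$. Then
\[
(\Ds\omega+D^2\varphi)(Lx):b=c\,(\Ds\tilde\omega+D^2\tilde\varphi)(x):L^{-1}bL^{-\top}.
\]
The constant $c$ does not depend on $\eps$. After renaming $\eps$ and rescaling, we find for each
$a\in\Sigma$ and $\eps>0$ a constant $K_a\ge1$ such that, for all $\delta>0$, every
$\omega\in\mathcal B_\delta$ has a $\varphi$ with $\|\varphi\|\le K_a\delta^2$ and
$\Ds\omega+D^2\varphi\in\K(a,\eps/2,K_a)$. For $a=0$ this follows from part (i). If
$|a'-a|<\eps/(2K_a)$, then $\K(a,\eps/2,K_a)\subset\K(a',\eps,K_a)$. Finitely many of these balls
cover the compact set $\Sigma$, and (ii) follows.
\end{pf}

\section{Line integrals of flat forms}

Let $X=X_0+M+V$ be a continuous semimartingale in $\R^d$ on $[0,T]$, under the usual conditions.
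Write $[X]=\tr\langle M\rangle$, and ``ucp'' for uniform convergence on $[0,T]$ in probability.
For smooth $\omega$ let
\[
\I_t(\omega)=\int_0^t\omega(X)\circ dX=\int_0^t\omega(X)\cdot dX
+\frac12\int_0^t\Ds\omega(X):d\langle M\rangle .
\]
If $v=\omega+\nabla\varphi$ with $\varphi$ smooth, It\^o's formula gives, almost surely for all $s<t$,
\begin{equation}\label{key}
\I_t(\omega)-\I_s(\omega)=\int_s^tv(X)\cdot dX-\varphi(X_t)+\varphi(X_s)
+\frac12\int_s^t\Ds v(X):d\langle M\rangle .
\end{equation}

We call $X$ \emph{normalized} if $d[X]+d|V|\le dt$. Then $d\langle M\rangle=a_t\,dt$ with $a$
predictable and $\Sigma$-valued. In general, let $c_t=t+[X]_t+|V|_t$ and
$T(u)=\inf\{t:c_t\ge u\}\wedge T$. The process $(X_{T(u)})_{u\le R}$ is normalized. On
$\{c_T\le R\}$ it is a reparametrization of $X$ followed by a constant path. Stochastic integrals
and $p$-variation commute with this time change. So in proving almost sure statements or
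convergence in probability we may assume that $X$ is normalized.

\begin{lem}\label{small}
If $\omega_n\in\mathcal B_{\delta_n}$ and $\delta_n\to0$, then $\I(\omega_n)\to0$ ucp.
\end{lem}
\begin{pf}
Let $X$ be normalized. Fix $\eps>0$, and take $K$, $\varphi_{n,j}$, $v_{n,j}$ from Theorem
\ref{gauge}(ii). Then
\[
R_n=\max_{j\le N}\Bigl(\|\varphi_{n,j}\|+\sup_{t\le T}\Bigl|\int_0^tv_{n,j}(X)\cdot dX\Bigr|\Bigr)
\to0\quad\text{in probability.}
\]
Divide $[0,T]$ into $l$ equal intervals, and let $\bar a$ equal the average of $a$ on each of them.
On each interval use (\ref{key}) with the index $j$ for which $\bar a\in\Sigma_j$. This choice need
not be adapted, since the $N$ identities hold simultaneously. We get
\[
\inf_{t\le T}\I_t(\omega_n)\ge-2lR_n-\frac{\eps T}2-\frac K2\int_0^T|a_t-\bar a_t|\,dt .
\]
The last integral tends to zero almost surely as $l\to\infty$. Let $n\to\infty$, then
$l\to\infty$, then $\eps\to0$. Finally repeat the argument for $-\omega_n$.
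\end{pf}

We shall use the homotopy identity
\[
\omega(x+z)-\omega(x)=\nabla_x\int_0^1\omega(x+tz)\cdot z\,dt+\int_0^1\curl\omega(x+tz)\,z\,dt .
\]
Averaging it over $z$ shows that a smooth $\omega$ with $\|\curl\omega\|\le1$ can be written as
\begin{equation}\label{homotopy}
\omega=\omega*\rho_\delta+\nabla\psi+2\omega',\qquad\omega'\in\mathcal B_\delta,\qquad
\|\psi\|\le\delta\|\omega\| ,
\end{equation}
with $\psi$ smooth.

\begin{defi}
A flat form is a vector field $\omega\in L^\infty_{\rm loc}(\R^d)$ whose distributional curl is in
$L^\infty_{\rm loc}$. We say that $\omega_n\to\omega$ weakly if $\omega_n\to\omega$ as distributions
and the sequences $\omega_n$ and $\curl\omega_n$ are bounded in $L^\infty$ on every ball.
\end{defi}

\begin{thm}\label{flat}
Let $X$ be a continuous semimartingale in $\R^d$. The map $\I$ has a unique extension to a linear map
from flat forms to continuous adapted processes such that $\I(\omega_n)\to\I(\omega)$ ucp whenever
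$\omega_n\to\omega$ weakly. For locally Lipschitz $f$,
\begin{equation}\label{exact}
\I_t(\nabla f)=f(X_t)-f(X_0).
\end{equation}
If $\omega$ and $\curl\omega$ are bounded, there is a Lipschitz function $\varphi$, not depending on
$X$, such that $\I(\omega)+\varphi(X)$ is a semimartingale.
\end{thm}
\begin{pf}
First let $\omega_n$ be smooth and tend weakly to zero. We claim that $\I(\omega_n)\to0$ ucp. The
paths of $X$ are bounded, so we may multiply by a cutoff and a constant. Thus we assume that the
$\omega_n$ lie in $\mathcal B_1$ and have a common compact support. For fixed $\delta$ we have
$\omega_n*\rho_\delta\to0$ in $C^1$. This remains true with $\delta=\delta_n$ tending to zero slowly
enough. The claim now follows from (\ref{homotopy}) and Lemma \ref{small}.

Consequently, for a flat form $\omega$, the processes $\I(\omega*\rho_\delta)$ have a ucp limit
$\I(\omega)$ as $\delta\to0$. Every smooth sequence tending weakly to $\omega$ gives the same limit.
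If $\omega_n\to\omega$ weakly, choose $\delta_n\to0$ so that
$\I(\omega_n*\rho_{\delta_n})-\I(\omega_n)\to0$ ucp. Since $\omega_n*\rho_{\delta_n}\to\omega$ weakly,
continuity follows. Uniqueness and (\ref{exact}) follow by mollification.

For the last claim we may assume $\omega_n=\omega*\rho_{1/n}\in\mathcal B_1$. Take $\varphi_n$ from
Theorem \ref{gauge}(i). These functions are uniformly bounded and uniformly Lipschitz, so along a
subsequence they converge locally uniformly to some $\varphi$. By (\ref{key}),
\[
Z^n=\I(\omega_n)+\varphi_n(X)-\varphi_n(X_0)+C_0([X]+|V|)
\]
is a continuous local submartingale starting from zero. Along a further subsequence, $Z^n$ converges
uniformly almost surely. Then $\sup_n|Z^n|$ is continuous and adapted, so the $Z^n$ can be localized
simultaneously. Their limit is therefore a local submartingale.
\end{pf}

\begin{rmk}{\rm
Let $d=2$, and close the path by a segment from $X_T$ to $X_0$ run during $[T,T+1]$. For a Borel
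subset $B$ of a fixed disc, let $\omega_B$ be the rotated gradient of the Newtonian potential of $1_B$,
so that $d\omega_B=1_B\,dx_1\wedge dx_2$. By Theorem \ref{flat}, $B\mapsto\I_{T+1}(\omega_B)$ is
countably additive in probability and vanishes on Lebesgue null sets. For a smooth loop its density
is the winding number. So every planar continuous semimartingale has a winding measure, a counterpart
of the vector measure $d_xL_t^x$ of Bouleau and Yor.}
\end{rmk}

For the rough path estimates we need a bound on short loops. Write $\int_{[x,y]}\omega$ for the integral
along the segment from $x$ to $y$.

\begin{lem}\label{loop}
Let $X$ be normalized, let $\omega$ be smooth with $\|\curl\omega\|\le1$, and let $1\le q<\infty$.
For $s<t\le T$,
\[
\Bigl\|\I_t(\omega)-\I_s(\omega)-\int_{[X_s,X_t]}\omega\Bigr\|_{L^q}\le C(d,q,T)\,(t-s).
\]
\end{lem}
\begin{pf}
The expression is linear in $\omega$. Use (\ref{homotopy}) with $\delta=(t-s)^{1/2}$, and recall that
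all moments of $\delta^{-1}\sup_{s\le u\le t}|X_u-X_s|$ are bounded. The gradient contributes nothing.

For $\omega'$, the integral along the segment is at most $\delta|X_t-X_s|$ in absolute value. Apply
Theorem \ref{gauge}(i) and (\ref{key}) to $\pm\omega'$. This gives fields $v_\pm$ with
$\|v_\pm\|\le C_0\delta$ and
\[
\pm\bigl(\I_t(\omega')-\I_s(\omega')\bigr)\ge\int_s^tv_\pm(X)\cdot dX-3C_0\delta^2 .
\]
So the contribution of $\omega'$ is $O(\delta^2)$ in $L^q$.

Finally let $h=\curl(\omega*\rho_\delta)$, so that $\|h\|\le1$ and $\|Dh\|\le C/\delta$. Differentiation gives
\[
\omega*\rho_\delta(y)-\nabla_y\int_{[x,y]}\omega*\rho_\delta
=\int_0^1r\,h(x+r(y-x))(y-x)\,dr=:\zeta_x(y).
\]
Hence the contribution of $\omega*\rho_\delta$ is $\int_s^t\zeta_{X_s}(X_u)\circ dX_u$. Since
$|\zeta_x(y)|\le|y-x|$ and $|D\zeta_x(y)|\le C(1+|y-x|/\delta)$, this too is $O(\delta^2)$ in $L^q$.
\end{pf}

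\section{Rough path lifts of Lipschitz functions}

If $f$ and $g$ are Lipschitz, then $g\nabla f$ is a flat form, with curl
$\nabla f\otimes\nabla g-\nabla g\otimes\nabla f$. So we can make the following definition.

\begin{defi}
Set $\int_0^tg(X)\circ df(X)=\I_t(g\nabla f)$. For Lipschitz $F:\R^d\to\R^m$ and $Y=F(X)$, define
$\bY=(Y,\YY)$ by
\[
\YY^{ij}_{s,t}=\int_s^tF_i(X)\circ dF_j(X)-Y^i_s(Y^j_t-Y^j_s).
\]
\end{defi}
For smooth $F$ this is the usual Stratonovich lift of the semimartingale $Y$. We use the terminology of
\cite{FV}. The norm $\|\bY\|_{p\text{-var}}$ is the $p$-variation in the Carnot--Carath\'eodory metric.
It is subadditive over adjacent intervals, and its $p$-th power is comparable to the supremum over
partitions of $\sum(|Y_{t_{i+1}}-Y_{t_i}|^p+|\YY_{t_i,t_{i+1}}|^{p/2})$.

\begin{thm}\label{lift}
Let $X$ be a continuous semimartingale in $\R^d$, let $F:\R^d\to\R^m$ be Lipschitz, and let $2<p<3$.

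(i) Almost surely $\bY$ is a geometric $p$-rough path.

(ii) If $F_n\to F$ locally uniformly and $\sup_n\Lip(F_n)<\infty$, then the lifts of $F_n(X)$ converge to
$\bY$ in probability in the $p$-variation metric.

(iii) Inequality (\ref{BDG}) holds for all $0<q<\infty$, with $C=C(d,m,p,q)$.
\end{thm}
\begin{pf}
For (i) and (ii) let $X$ be normalized. In the situation of (ii),
$F_{n,i}\nabla F_{n,j}\to F_i\nabla F_j$ weakly. So by Theorem \ref{flat} the lifts converge in
probability, uniformly in $(s,t)$. Taking $F_n$ smooth shows that $\bY$ satisfies Chen's relation and that
the symmetric part of $\YY_{s,t}$ is $\frac12(Y_t-Y_s)^{\otimes2}$.

For smooth $F$, $\YY^{ij}_{s,t}$ is the sum of two terms. One is the expression in Lemma \ref{loop} for
$\omega=F_i\nabla F_j$. The other is $\int_{[X_s,X_t]}(F_i-F_i(X_s))\nabla F_j$, which is bounded by
$\Lip(F)^2|X_t-X_s|^2$. Thus for every $q\ge1$,
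\begin{equation}\label{kolm}
\|Y_t-Y_s\|_{L^{2q}}^2+\|\YY_{s,t}\|_{L^q}\le C(d,m,q,T)\Lip(F)^2(t-s).
\end{equation}
By Fatou's lemma this holds for all Lipschitz $F$. Kolmogorov's criterion for rough paths
\cite[Theorem 3.1]{FH} now bounds all moments of the $\alpha$-H\"older rough path norms,
$1/3<\alpha<1/2$, uniformly over maps with a given Lipschitz bound. Interpolation with the uniform
convergence proves (ii). Taking $F_n$ smooth proves (i).

For (iii) assume $\Lip(F)\le1$. Suppose first that $[X]_T\le R^2$ and $|V|_T\le R$ for a constant $R$.
Replace $X$ by $X/R$ and $F$ by $F(R\,\cdot)/R$, and change time using the clock $t/T+[X]_t+|V|_t\le3$.
Then (\ref{kolm}) and Kolmogorov's criterion give
\begin{equation}\label{bounded}
\E\|\bY\|_{p\text{-var}}^{2q}\le CR^{2q}.
\end{equation}
In general let $H_t=[X]_t+|V|_t^2$ and $T_k=\inf\{t:H_t>4^k\}\wedge T$ for $k\in\Z$. Let $N_k$ be the norm of
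$\bY$ on $[T_k,T_{k+1}]$. It vanishes outside the event $\{T_k<T\}=\{H_T>4^k\}$, which belongs to
$\mathcal F_{T_k}$. Conditioning on this event, (\ref{bounded}) gives
$\E N_k^{2q}\le C2^{2kq}\PP(H_T>4^k)$. Now
\[
\|\bY\|_{p\text{-var}}\le\sum_kN_k\le CH_T^{1/4}\sup_k2^{-k/2}N_k .
\]
By the Cauchy--Schwarz inequality,
\[
\E\|\bY\|_{p\text{-var}}^q\le C\bigl(\E H_T^{q/2}\bigr)^{1/2}
\Bigl(\sum_k2^{kq}\PP(H_T>4^k)\Bigr)^{1/2}\le C\,\E H_T^{q/2}.
\]
\end{pf}

\begin{rmk}{\rm
If $f,g$ are Lipschitz and $g$ is bounded, Theorem \ref{flat} gives $\int g(X)\circ df(X)=Z-\varphi(X)$,
with $Z$ a semimartingale and $\varphi$ Lipschitz. This is a Lipschitz function of the semimartingale
$(X,Z)$. So, up to localization, the class of Lipschitz functions of finite dimensional continuous
semimartingales is closed under Stratonovich integration as well as under Lipschitz maps.}
\end{rmk}

The Lipschitz condition cannot be replaced by any weaker modulus of continuity.

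\begin{exap}{\rm
Let $\varpi$ be a concave modulus with $\varpi(r)/r\to\infty$ as $r\to0$. By placing increasingly fine
sawtooth functions on disjoint intervals, we get a function $g$ on $\R$ with modulus $\varpi$, support in
$[0,1]$ and unbounded variation. Let $g_n=g*\rho_{1/n}$. Let $B$ be a real Brownian motion, with occupation
density $L$ at time $1$. For $u\in C_b(\R)$ put $N^u=\int u(B)\,dB$. Then
\[
\int_0^1g_n(B)\circ dN^u=\int_0^1g_n(B)u(B)\,dB+\frac12\int_\R u\,g_n'\,L\,dx .
\]
The first term on the right converges. Suppose the second converged in probability for every $u$. By the
Banach--Steinhaus theorem it would be bounded in probability, uniformly over $n$ and $\|u\|\le1$. Then
$\int|g_n'|L\,dx$ would be bounded in probability. This is false, because $\int|g_n'|\to\infty$ and
$\inf_{[-1,2]}L>0$ with positive probability. So for some planar martingale $X=(B,N^u)$ and
$F(x)=(g(x_1),x_2)$, the lifts of the smooth approximations $(g_n(B),N^u)$ do not converge.}
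\end{exap}

\section{Riemann sums and differential equations}

It remains to show that $\bY$ can be computed from the path $Y$ alone. For each $n$, let
$0=\tau_0\le\tau_1\le\cdots$ be stopping times with $\tau_i=T$ for all large $i$ almost surely. We omit
the index $n$, and assume that $\Delta_n=\max_i(\tau_{i+1}-\tau_i)\to0$ in probability. For Lipschitz $G$ put
\[
G_i^*=\sup_{\tau_i\le t\le\tau_{i+1}}|G(X_t)-G(X_{\tau_i})|,\qquad Q_n(G)=\E\sum_i(G_i^*)^2 .
\]
In this section constants may also depend on $T$. If $X$ is normalized, Doob's inequality gives
$\E\sum_i\sup_{\tau_i\le t\le\tau_{i+1}}|X_t-X_{\tau_i}|^2\le C$, and so $Q_n(G)\le C\Lip(G)^2$.

We use two facts about a finite measure $\lambda$ on $\R^d$ and its decomposability bundle $W(x)$, which is a
Borel field of linear subspaces of $\R^d$.
\begin{itemize}
\item[(a)] Every Lipschitz function is differentiable along $W(x)$ at $\lambda$-a.e.\ $x$
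\cite[Theorem 1.1]{AM}.
\item[(b)] Let $w$ be a bounded Borel vector field. Suppose that $\partial_wu_n\to0$ weakly$^*$ in
$L^\infty(\lambda)$ whenever $u_n\in C_c^1$ tend uniformly to zero with bounded Lipschitz constants. Then
$w(x)\in W(x)$ for $\lambda$-a.e.\ $x$. Conversely, if $w(x)\in W(x)$ a.e., then
$\partial_wf_n\to\partial_wf$ weakly$^*$ whenever $f_n\to f$ uniformly with bounded Lipschitz constants
\cite[Theorem 1.3]{ABM}.
\end{itemize}

\begin{lem}\label{approx}
Let $X$ be normalized, $f$ Lipschitz and $\eta>0$. There is a smooth $\tilde f$ with
$\Lip(\tilde f)\le\Lip(f)$ and $\limsup_nQ_n(f-\tilde f)\le\eta$.
\end{lem}
\begin{pf}
Assume $\Lip(f)\le1$. Let $\lambda(B)=\E\int_0^T1_B(X_t)\,dt$. Let $\hat a(x)$ be the conditional mean of
$a_t$ given $X_t=x$ under $\PP\otimes dt$, and let $\Pi(x)$ be the orthogonal projection on its range.
The nonnegative quantity $(\Id-\Pi(X_t)):a_t$ has mean zero, so it vanishes almost everywhere.

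Let $u_n$ be as in (b), and let $\chi\in C_c^\infty$. By approximation in $C^1$ we may take $u_n$ smooth.
The forms $\chi u_ne_i$ tend weakly to zero, so $\I_T(\chi u_ne_i)\to0$ in probability. Since also
$\|u_n\|\to0$, the bounded random variables $\int_0^T\chi(X_t)\nabla u_n(X_t)\cdot a_te_i\,dt$ tend to zero in
probability. Taking expectations, $\int\chi\,\nabla u_n\cdot\hat ae_i\,d\lambda\to0$. By (b), the range of
$\Pi(x)$ lies in $W(x)$ almost everywhere.

By (a) and (b), the derivatives of $f*\rho_\delta$ along the fields $\Pi e_i$ converge weakly in
$L^2(\lambda)$ to those of $f$. By Mazur's lemma, convex combinations converge strongly. Fix $s\in(0,1)$.
Using the theorems of Egorov and Lusin, we find such a convex combination $\tilde f$, a compact set $B$ and
$r>0$ with the following properties: $\lambda(B^c)\le s$, the map $\Pi$ is continuous on $B$, and
$G=f-\tilde f$ satisfies
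\[
|G(x+\Pi(x)z)-G(x)|\le s|z|\qquad(x\in B,\ |z|\le r).
\]
Let $\sigma_i=\inf\{t\ge\tau_i:X_t\in B\}\wedge\tau_{i+1}$. By Doob's inequality, the intervals
$[\tau_i,\sigma_i]$ contribute at most $C\,\E\sum_i(\sigma_i-\tau_i)\le Cs$ to $Q_n(G)$. For
$\sigma_i<t\le\tau_{i+1}$ put $z=X_t-X_{\sigma_i}$ and $\Pi_i=\Pi(X_{\sigma_i})$. Then
\[
|G(X_t)-G(X_{\sigma_i})|\le s|z|+2|z|^2/r+2|(\Id-\Pi_i)z| .
\]
By the Burkholder--Davis--Gundy inequalities, the three terms contribute at most $Cs^2$,
$Cr^{-2}\E\Delta_n$ and
\[
C\,\E\Delta_n+C\,\E\sum_i\int_{\sigma_i}^{\tau_{i+1}}(\Id-\Pi_i):a_t\,dt
\]
respectively. The last integrand is at most one, and it equals $(\Pi(X_t)-\Pi_i):a_t$. On $\{X_t\in B\}$ it
tends to zero uniformly in probability, because $\Pi$ is uniformly continuous on $B$. Hence
$\limsup_nQ_n(G)\le Cs$.
\end{pf}

For Lipschitz $G$ and $f$ write
\[
D_i(G,f)=\int_{\tau_i}^{\tau_{i+1}}G(X)\circ df(X)-G(X_{\tau_i})\bigl(f(X_{\tau_{i+1}})-f(X_{\tau_i})\bigr).
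\]

\begin{lem}\label{error}
Let $X$ be normalized and $\eps>0$. There is $K=K(\eps,d,T)$ such that, for all $1$-Lipschitz $G$ and $f$,
\[
\limsup_n\E\sup_l\Bigl|\sum_{i<l}D_i(G,f)\Bigr|\le\eps T+K(Q+Q^{1/2}),\qquad Q=\limsup_nQ_n(G).
\]
\end{lem}
\begin{pf}
Let $\bar a$ be a continuous adapted $\Sigma$-valued process. We prove, for fixed $n$, that
\begin{equation}\label{fixedn}
\E\sup_l\Bigl|\sum_{i<l}D_i\Bigr|\le\eps T+K\Bigl(Q_n(G)+Q_n(G)^{1/2}
+\E\sum_i\int_{\tau_i}^{\tau_{i+1}}|a_t-\bar a_{\tau_i}|\,dt\Bigr).
\end{equation}
As $n\to\infty$ the last expectation tends to $\E\int_0^T|a_t-\bar a_t|\,dt$. The choice
$\bar a_t=h^{-1}\int_{(t-h)^+}^ta_u\,du$ makes this arbitrarily small, so the lemma will follow. By
mollification, Theorem \ref{flat}, Fatou's lemma and dominated convergence, it is enough to prove
(\ref{fixedn}) for smooth $G$ and $f$.

For $k\in\Z$ let $\vartheta_k$ be smooth, with $\vartheta_k(y)=y$ for $|y|\le2^k$, $|\vartheta_k|\le2^{k+1}$ and
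$|\vartheta_k'|\le1$. On $\R^{d+1}$ define
\[
\omega_k(x,c)=\vartheta_k(G(x)-c)\,(\nabla f(x),0).
\]
Then $\omega_k/2\in\mathcal B_{2^k}$, and we apply Theorem \ref{gauge}(ii) to it in dimension $d+1$. Let
\[
\sigma_{i,k}=\inf\{t\ge\tau_i:|G(X_t)-G(X_{\tau_i})|\ge2^k\}\wedge\tau_{i+1}.
\]
The process $G(X)$ is constant on $[\tau_i,\inf_k\sigma_{i,k}]$. Hence $D_i$ is the sum over $k$ of the
Stratonovich integrals of $\omega_k$ along $(X_t,G(X_{\tau_i}))$ over $[\sigma_{i,k-1},\sigma_{i,k}]$. This
process has covariance $a_t\oplus0$. Apply (\ref{key}) with the $\mathcal F_{\tau_i}$-measurable index $j$
for which $\bar a_{\tau_i}\oplus0\in\Sigma_j$. The $k$-th integral is then at least
\[
\int_{\sigma_{i,k-1}}^{\sigma_{i,k}}H\cdot dX-4K4^k
-\int_{\sigma_{i,k-1}}^{\sigma_{i,k}}\bigl(\eps+K|a_t-\bar a_{\tau_i}|\bigr)\,dt ,
\]
where $H$ is predictable and $|H|\le2K2^k$ on $(\sigma_{i,k-1},\sigma_{i,k}]$. Set $H=0$ outside these
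intervals. Only indices with $2^{k-1}\le G_i^*$ can give a nonempty interval. Summing over them, we obtain
\[
D_i\ge\int_{\tau_i}^{\tau_{i+1}}H\cdot dX-CK(G_i^*)^2
-\int_{\tau_i}^{\tau_{i+1}}\bigl(\eps+K|a_t-\bar a_{\tau_i}|\bigr)\,dt ,
\]
with $|H|\le4K\max_iG_i^*$. Therefore $\E\sup_t|\int_0^tH\cdot dX|\le CKQ_n(G)^{1/2}$. Replacing $f$ by $-f$
gives the matching upper bound, and (\ref{fixedn}) follows after enlarging $K$.
\end{pf}

\begin{thm}\label{WZ}
Let $X$ be a continuous semimartingale in $\R^d$, and take any stopping time partitions as above.

(i) For Lipschitz $f$ and $g$, the sums in (\ref{sums}) converge ucp to $\int g(X)\circ df(X)$.

(ii) Let $F:\R^d\to\R^m$ be Lipschitz, and let $Y^n$ be the linear interpolation of $Y=F(X)$ at the times
$\tau_i$. For $2<p<3$, the lifts of $Y^n$ by their iterated Stieltjes integrals converge to $\bY$ in
probability in the $p$-variation metric.
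\end{thm}
\begin{pf}
We may assume that $X$ is normalized. Indeed, the time change of Section 4 turns $\tau_i$ into the stopping
times $c_{\tau_i}\wedge R$, which we complete by the times $(c_T+j/n)\wedge R$. The mesh still tends to zero.
The argument below does not depend on the speed at which the segments of $Y^n$ are run.

(i) Assume $\Lip(f),\Lip(g)\le1/2$. Write $\nabla_if=f(X_{\tau_{i+1}})-f(X_{\tau_i})$ and
\[
A_i(g,f)=D_i(g,f)-\tfrac12\nabla_ig\,\nabla_if .
\]
The error of the Riemann sum at time $\tau_l$ is $\sum_{i<l}A_i(g,f)$. The form $A_i$ is bilinear. It is
antisymmetric by (\ref{exact}) applied to $fg$. Given $\eta>0$, take $\tilde f,\tilde g$ from Lemma
\ref{approx} and write
\[
A_i(g,f)=A_i(g-\tilde g,f)-A_i(f-\tilde f,\tilde g)+A_i(\tilde g,\tilde f).
\]
The partial sums of the last term tend to zero uniformly in probability, because $\tilde f(X)$ and
$\tilde g(X)$ are continuous semimartingales \cite[Chapter II]{Pro}. Consider either of the other two terms.
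By Lemma \ref{error} and the Cauchy--Schwarz inequality, the expected supremum of its absolute partial sums
has upper limit at most
\[
\eps T+K(\eta+\eta^{1/2})+C\eta^{1/2}.
\]
Let $\eta\to0$ and then $\eps\to0$. Between partition points there is one more error term. It is the area
of $(g(X),f(X))$ over an interval of length at most $\Delta_n$, and it tends to zero uniformly by continuity.

(ii) Let $A_i$ now be the antisymmetric part of $\YY_{\tau_i,\tau_{i+1}}$. By Chen's relation, the second level
of the lift of $Y^n$ between $\tau_k$ and $\tau_l$ is $\YY_{\tau_k,\tau_l}-\sum_{k\le i<l}A_i$. By part (i) and
the continuity of $\bY$, the lifts converge uniformly in probability. Theorem \ref{lift}(iii) with $q=2$,
applied on each $[\tau_i,\tau_{i+1}]$, gives $\E\sum_i|A_i|\le C\Lip(F)^2$. The $p$-variation norm of the lift
of $Y^n$, restricted to the times $\tau_i$, is at most
\[
C\Bigl(\|\bY\|_{p\text{-var}}+\Bigl(\sum_i|A_i|\Bigr)^{1/2}\Bigr).
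\]
Any time interval splits into an interval between vertices and at most two pieces of segments, so the
unrestricted norm obeys the same bound with a larger constant. These norms are thus bounded in probability
for every $p\in(2,3)$. Interpolation completes the proof.
\end{pf}

In particular $\bY$ is almost surely a function of the path $Y$, and does not depend on the representation
$Y=F(X)$. By localization the theorem also holds for locally Lipschitz functions. Lyons' continuity theorem
\cite{Ly,FV} now gives a Wong--Zakai theorem.

\begin{cor}
Let $Y=F(X)$, with $F:\R^d\to\R^m$ locally Lipschitz and $X$ a continuous semimartingale. Let $U_1,\dots,U_m$
be vector fields of class $C_b^3$ on a Euclidean space. Then the solutions of the ordinary differential
equations $dZ^n=\sum_jU_j(Z^n)\,dY^{n,j}$, $Z^n_0=z$, converge ucp. The limit is the unique solution of the
rough differential equation $dZ=U(Z)\,d\bY$, $Z_0=z$, and so it does not depend on the partitions.
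\end{cor}

\end{document}
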